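\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{letthm}{Theorem}
\renewcommand{\theletthm}{\Alph{letthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Nm}{Nm}

\title[Attraction rates and valuative attractors]{Attraction rates and valuative attractors for superattracting germs in arbitrary dimension}
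\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a dominant superattracting self-map of a normal complex germ of any dimension, smooth or singular. We prove that the attraction rates of its iterates satisfy $c(f^n)=(a(n)+o(1))c_\infty^n$, where $a$ is almost periodic and bounded away from zero. This follows from a global description of the dynamics on valuations. After normalization, the orbit of every quasimonomial valuation is asymptotic to a unique orbit in a locally compact attractor, on which $f$ acts by an isometry.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,0)$ be a germ of a normal complex space of dimension $d\geq1$, for instance $(\C^d,0)$, and let $(R,\m)$ be its completed local ring. Consider a holomorphic germ $f\colon(X,0)\to(X,0)$ that is \emph{dominant}, meaning of generic rank $d$. Its \emph{attraction rate} $c(f)$ is the largest $i$ with $f^*\m\subseteq\m^i$, and $f$ is \emph{superattracting} if $c(f^n)\geq2$ for some $n$. The sequence $c(f^n)$ is supermultiplicative, so $c(f^n)^{1/n}$ tends to its supremum $c_\infty$.

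Dimension two is well understood. On $(\C^2,0)$, Favre and Jonsson \cite{FJ} proved that $c_\infty$ is a quadratic integer and that $c(f^n)/c_\infty^n$ is bounded away from zero. Gignac and Ruggiero \cite{GR14} proved that $c(f^n)$ is eventually a linear recurrence sequence. They later extended their analysis to normal surface singularities \cite{GR21}, where the recurrence fails only for certain finite germs at cusps. Jonsson asked what happens in higher dimension; see \cite[OP5, OP6]{Aba}. Recurrences cannot be the answer, since they fail for a monomial map of $\C^3$ (Example~\ref{ex:monomial}). Our first theorem identifies the regularity that persists. Recall that a sequence is \emph{almost periodic}, in Bohr's sense, if it is a uniform limit of finite sums $\sum_j b_je^{in\theta_j}$.

\begin{letthm}\label{thm:A}
Let $f\colon(X,0)\to(X,0)$ be a dominant superattracting germ. Then $c_\infty<\infty$, and there is an almost periodic sequence $a\colon\Z\to\R$ with $\inf a>0$ such that
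\[
c(f^n)=(a(n)+o(1))\,c_\infty^n .
\]
In particular, $\kappa c_\infty^n\leq c(f^n)\leq c_\infty^n$ for some $\kappa>0$ and all $n$.
\end{letthm}

The map need not be finite, and the singularity need not be isolated.

The results of \cite{GR14,GR21} rest on a global attraction theorem. In the valuation space of a surface germ, all quasimonomial valuations are attracted to an invariant point, segment or circle (\cite[Theorem 3.1]{GR14}, \cite[Theorem B]{GR21}). Our main result is a global attraction theorem in every dimension.

To state it, let $\V$ be the set of valuations on $R$ that are centered at $\m$ and have \emph{finite level}, meaning that each derivation of $R$ lowers values by a bounded amount. This set contains all quasimonomial valuations centered at $\m$, and it plays the role of the valuations of finite thinness in \cite{GR14}. For semivaluations $\nu,\nu'$ on $R$, put $(f_*\nu)(\phi)=\nu(f^*\phi)$ and
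\[
T\nu=c_\infty^{-1}f_*\nu,\qquad \dist(\nu,\nu')=\inf\{l\geq0: e^{-l}\nu\leq\nu'\leq e^l\nu\}.
\]
This is Thompson's metric, whose projective version is the angular distance of \cite{GR21}. The map $T$ does not expand it. The \emph{weak} topology is that of pointwise convergence.

\begin{letthm}\label{thm:B}
Let $f$ be as in Theorem~\ref{thm:A}, and let $\A$ be the set of all weak limit points of the sequences $T^n\nu$, for $\nu\in\V$.
\begin{enumerate}
\item[1.] All elements of $\A$ are centered at $\m$ and take the value $+\infty$ on the same prime $\p\neq\m$. The metric $\dist$ is finite on $\A$, and its closed balls in $\A$ are compact.
\item[2.] The map $T\colon\A\to\A$ is a bijective isometry with relatively compact orbits.
\item[3.] Let $\nu\in\V$. Then $T^n\nu(\phi)\to\infty$ for $\phi\in\p$, and there is a unique $r(\nu)\in\A$ such that
\[
T^n\nu(\phi)-T^nr(\nu)(\phi)\to0\qquad\text{for all }\phi\in R\smallsetminus\p.
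\]
The map $r\colon\V\to\A$ is surjective and non-expanding.
\end{enumerate}
\end{letthm}

Thus for each $\phi$, the sequence $\nu(\phi\circ f^n)/c_\infty^n$ either tends to infinity or is asymptotic to an almost periodic sequence. Almost periodicity is the best possible conclusion here. In every dimension $d\geq2$, the attractor can contain a torus of dimension $d-1$ on which $T$ is a translation of infinite order (Example~\ref{ex:cusp}). Two situations allow us to say more.

\begin{letthm}\label{thm:C}
Let $f$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item[1.] If $X$ is smooth, then $\A$ is contractible.
\item[2.] Suppose that $(f^n)^*\m\subseteq wR$ for some $n\geq1$ and $w\in\m$. Then $\A$ is a single ray of fixed points. Hence every $T^n\nu$ with $\nu\in\V$ converges weakly to a multiple of one eigenvaluation, and $c(f^n)/c_\infty^n$ converges.
\end{enumerate}
\end{letthm}

On $(\C^d,0)$, the hypothesis in part 2 says that an iterate contracts a hypersurface to the origin. For $d=2$, part 2 recovers the uniqueness of the eigenvaluation of a non-finite germ \cite[\S4]{GR14}.

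One natural question is left open. For smooth $X$ we expect some iterate of $T$ to be the identity on $\A$, as in dimension two and in the finite-dimensional theory of Akian and Gaubert \cite{AG}. This would make $a(n)$ periodic. We do not prove it.

The arguments of \cite{FJ,GR14,GR21} depend on the valuation space being one-dimensional. In higher dimension, the closest work we know is that of Dang and Favre \cite{DF}, extended in \cite{AX}, which constructs eigenvaluations for polynomial maps under the gap condition $\lambda_1^2>\lambda_2$. We assume no gap and use no fixed point theorem. In place of the Jacobian formula, we track how much derivations lower a valuation.

The proof has two main steps. The first is a Noetherian induction over invariant subvarieties, which gives the lower bound $c(f^n)\geq\kappa c_\infty^n$. It uses the principle, due to Favre \cite{Fav} and Dinh \cite{Din}, that maximal growth of ramification is carried by a periodic subvariety. The second step shows that orbits are relatively compact for $\dist$. Here a Wronskian estimate, in the spirit of \cite{BM}, controls a valuation on $(f^j)^*W$ with an error that depends on the subspace $W$ only through its dimension. Dividing by $c_\infty^j$ makes this error negligible. The uniform approximation argument of Ein, Lazarsfeld and Smith \cite{ELS} then passes from finite-dimensional subspaces to all functions.

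The proofs are formal. From now on, $k$ is an algebraically closed field of characteristic zero, $R$ is a complete normal local domain of dimension $d$ with coefficient field $k$, and $f^*$ is a local $k$-endomorphism of $R$. Dominance means that $f^*$ is injective and its differential has generic rank $d$. We write $c=c_\infty$ and $f^{n*}=(f^n)^*$. Characteristic zero is essential to the method. For what can happen in characteristic $p$, see Shibata \cite{Shi}.

In \S1 we prove three lemmas on valuations of finite level, and in \S2 we study orbits near an invariant subvariety. The two main steps occupy \S3 and \S4. The theorems are deduced in \S5, and \S6 contains the examples.

\section{Valuations of finite level}

\subsection{Definitions}
Semivaluations on a $k$-algebra take values in $[0,+\infty]$ and vanish on $k^*$. The \emph{center} of $\mu$ is the prime $\{\mu>0\}$, and its \emph{support} is $\{\mu=\infty\}$. A \emph{valuation} is a semivaluation with zero support. It extends to the fraction field, and its center need not be maximal. The value of an ideal is the least value of its elements. For a prime $\q$, we write $\ord_\q$ for the $\q$-adic order in the localization at $\q$. On $R$ we abbreviate $\ord_\m$ to $\ord$. The letter $C$ denotes constants that may change from line to line.

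In this section $(S,\n)$ is a complete normal local domain with coefficient field $k$ and fraction field $L$. It is finite over a subring $S_0=k[[u_1,\dots,u_e]]$, and we assume $e\geq1$. Differentials are always the continuous ones: if $S=k[[x]]/I$, then $\Omega_S$ is the free module on the $dx_i$ modulo $dI$. The $du_i$ form a basis of $\Omega_L=\Omega_S\otimes L$, and a \emph{derivation of $L$} is an element of the dual space.

\begin{defi}
An operator $D$ \emph{lowers $\mu$ by at most $\tau$} if $\mu(D\psi)\geq\mu(\psi)-\tau$ for all $\psi$. A valuation $\mu$ on $S$ has \emph{level at most $\tau$} if each $\partial/\partial u_i$ lowers $\mu|_{S_0}$ by at most $\tau$.
\end{defi}

For a derivation, such an inequality passes from a domain to its fraction field by the quotient rule. If $\mu$ has finite level, then every derivation of $L$ lowers $\mu$ by a bounded amount. Indeed, the completion of $L$ is finite-dimensional over that of $\Frac S_0$, so its norm is equivalent to a coordinate norm. Finiteness of the level is therefore independent of $S_0$.

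Quasimonomial valuations have finite level. A multiple of any derivation preserves the regular local ring on which such a valuation is monomial, and this multiple lowers values by at most the largest weight.

\subsection{An Izumi inequality}
We use the Izumi--Rees theorem \cite{HS}: on a complete local domain, a divisorial valuation centered at the maximal ideal is bounded above by a multiple of the order function.

\begin{lem}\label{lem:izumi}
Let $\q\neq0$ be a prime of $S$. There is a constant $C$ such that $\mu\leq C\tau\ord_\q$ on $S$ for every valuation $\mu$ with center $\q$ and level at most $\tau$. If $\q=\n$, this holds whatever the center of $\mu$.
\end{lem}

\begin{proof}
Let $\hat S_0\subseteq\hat S$ be the completed localizations at $\q\cap S_0$ and $\q$. By excellence, this is a finite extension of normal domains. The valuation $\mu$ extends by continuity to a semivaluation, and the level inequalities persist. If $\q=\n$, there is nothing to extend.

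Let $\psi\in\hat S_0$ have order $m$. By the Jacobian criterion for power series rings \cite[\S30]{Mat}, some partial derivative of $\psi$ of order at most $m$ is a unit. Hence $\mu(\psi)\leq m\tau$. Apply this to the norm $\Nm\phi\in\hat S_0$ of a nonzero $\phi\in S$, which is a multiple of $\phi$. The order of $\Nm\phi$ is a fixed linear combination of the values of $\phi$ under the extensions to $\hat S$ of the order valuation of $\hat S_0$. These extensions are divisorial, so $\mu(\phi)\leq\mu(\Nm\phi)\leq C\tau\ord_\q\phi$.
\end{proof}

In particular, every $\nu\in\V$ lies between two positive multiples of $\ord$.

\subsection{A criterion for metric convergence}

\begin{lem}\label{lem:metric}
Let $\eta_n$ and $\eta$ be valuations on $S$ of level at most $\tau$, all with value at least $\kappa>0$ on $\n$. Suppose that, along some filter, $\eta_n\to\eta$ uniformly on $W\smallsetminus\{0\}$ for each finite-dimensional $k$-subspace $W\subseteq S$. Then $\dist(\eta_n,\eta)\to0$ along that filter.
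\end{lem}

\begin{proof}
We first work on $S_0$, following \cite{ELS}. Let $\{\mu,\mu'\}=\{\eta_n,\eta\}$, in either order, and fix $m>1$. Eventually $|\mu-\mu'|\leq1$ on nonzero polynomials of degree at most $m/\kappa$. Truncating power series, we see that $\mu(\psi)\geq m$ implies $\mu'(\psi)\geq m-1$.

Let $\phi$ be a nonzero polynomial vanishing at $0$, and let $\gamma\geq(m+e\tau)/\mu(\phi)$ be rational. On a log resolution of $\phi$, choose \'etale coordinates $w_i$ near the center of $\mu$ in which $\phi$ is a unit times $\prod w_i^{a_i}$. If $\psi$ belongs to the multiplier ideal $\mathcal J(\phi^\gamma)$, then $\psi\det(\partial u/\partial w)$ is divisible by $\prod w_i^{\lfloor\gamma a_i\rfloor}$. The level bound gives $\mu(\det(\partial w/\partial u))\geq\sum\mu(w_i)-e\tau$. Therefore
\[
\mu(\psi)\geq\gamma\mu(\phi)-e\tau\geq m,
\]
and so $\mu'(\mathcal J(\phi^\gamma))\geq m-1$. When $l$ and $l\gamma$ are positive integers, subadditivity \cite[Theorem 9.5.20]{Laz} gives $\phi^{l\gamma}\in\mathcal J(\phi^{l\gamma})\subseteq\mathcal J(\phi^\gamma)^l$. Thus $\gamma\mu'(\phi)\geq m-1$. It follows that $\mu'\geq\frac{m-1}{m+e\tau}\,\mu$ on polynomials, and by continuity on $S_0$. Since $m$ is arbitrary, the distance $\epsilon_n$ between the restrictions of $\eta_n$ and $\eta$ to $S_0$ tends to zero.

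Now let $\eta^1=\eta,\eta^2,\dots,\eta^s$ be the extensions of $\eta|_{S_0}$ to $S$. For each $l>1$ choose an element of $S$ on which $\eta^l$ and $\eta$ differ. A suitable monomial $\theta$ in these elements satisfies $\eta^l(\theta)\neq\eta(\theta)$ for all $l>1$. For nonzero $\psi\in S$, compare the Newton polygons of its characteristic polynomial over $S_0$ with respect to $\eta_n$ and $\eta$. Once $\epsilon_n\leq1$, this gives an index $l$ with
\[
|\eta_n(\psi)-\eta^l(\psi)|\leq4\epsilon_n\,\eta(\Nm\psi).
\]

Let $\phi\in\n$ be nonzero, put $M=\ord_\n\phi$, and take $\psi=\phi\theta^{jM}$ for $j=0,\dots,s$. The right side is at most $C\epsilon_nM$, by the proof of Lemma~\ref{lem:izumi}. Two values of $j$ give the same $l$, and subtraction yields $|\eta_n(\theta)-\eta^l(\theta)|\leq C\epsilon_n$. As $\eta_n(\theta)\to\eta(\theta)$, this eventually forces $l=1$, independently of $\phi$. Hence $|\eta_n(\phi)-\eta(\phi)|\leq C\epsilon_nM\leq C\epsilon_n\eta(\phi)/\kappa$.
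\end{proof}

\subsection{Wronskians}
Nonzero elements $\phi_1,\dots,\phi_m\in L$ are \emph{orthogonal} for $\eta$ if $\eta(\sum a_i\phi_i)=\min_{a_i\neq0}\eta(\phi_i)$ for all $a_i\in k$. Every finite-dimensional subspace has an orthogonal basis, namely any basis adapted to the filtration defined by $\eta$. Let $z_1,\dots,z_e\in S$ have independent differentials, and let $\partial_1,\dots,\partial_e$ be the dual derivations.

\begin{lem}\label{lem:wronskian}
Let $\eta$ be a valuation centered at $\n$, and let $\phi_1,\dots,\phi_m$ be orthogonal for $\eta$. There are multi-indices $\alpha_1,\dots,\alpha_m$ with $|\alpha_j|<m$ such that
\[
\eta\big(\det(\partial^{\alpha_j}\phi_i)\big)\leq\textstyle\sum_i\eta(\phi_i).
\]
\end{lem}

\begin{proof}
By Kaplansky's theorem \cite{Kap}, $(L,\eta)$ embeds over $k$ in a field of Hahn series $\mathbb H=K((t^\R))$. Given an additive map $\chi\colon\R\to\Q$ and an arbitrary $k$-derivation $a\mapsto a'$ of $K$, the formula
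\[
\textstyle\sum a_\gamma t^\gamma\mapsto\sum(\chi(\gamma)a_\gamma+a_\gamma')t^\gamma
\]
defines a derivation of $\mathbb H$ that does not lower the valuation. Let $\mathcal D$ be the set of these derivations. Their common field of constants is $k$.

The leading terms $\ell_i$ of the $\phi_i$ are linearly independent over $k$. Let $U_j\subseteq\mathbb H^m$ be spanned by the vectors $(\Theta\ell_i)_i$, where $\Theta$ is a product of at most $j$ elements of $\mathcal D$. These spaces increase strictly until they become stationary. Their union is stable under $\mathcal D$, so its reduced echelon basis has entries in $k$. By the independence of the $\ell_i$, the union is $\mathbb H^m$. Thus $U_{m-1}=\mathbb H^m$, and $\det(\Theta_j\ell_i)\neq0$ for some products $\Theta_j$ of length less than $m$. This determinant is the leading term of $\det(\Theta_j\phi_i)$, which therefore has valuation $\sum\eta(\phi_i)$.

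Each $D\in\mathcal D$ is continuous and $\eta$ is centered at $\n$, so $D|_L=\sum D(z_i)\partial_i$. Hence $\Theta_j|_L$ is a combination of the $\partial^\alpha$ with $|\alpha|<m$, whose coefficients have nonnegative valuation. The Cauchy--Binet formula finishes the proof.
\end{proof}

\section{Dynamics near an invariant subvariety}

\subsection{Points}
Write $R$ as a quotient of $P=k[[x_1,\dots,x_N]]$ in such a way that $R$ is finite, of degree $b$, over $R_0=k[[x_1,\dots,x_d]]$. Levels on $R$ are measured using $R_0$. Lift $f^*$ to $P$.

A \emph{point} $p$ is a $k$-algebra homomorphism $\phi\mapsto\phi(p)$ from $P$ to the valuation ring of a complete real-valued field $(\K,v)$, which we enlarge freely. It defines a semivaluation $\nu_p(\phi)=v(\phi(p))$. We write $p\in X$ if $p$ factors through $R$, and similarly for subvarieties. For $\xi\in\K^N$ with $v(\xi):=\min v(\xi_i)>0$, define the point $p+\xi$ by
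\[
\phi(p+\xi)=\sum_\alpha(\partial_x^\alpha\phi)(p)\,\xi^\alpha/\alpha!.
\]
We call $p$ and $q$ \emph{$t$-close} if $q=p+\xi$ with $v(\xi)\geq t>0$. This is an equivalence relation. It implies $v(\phi(p)-\phi(q))\geq t$ for all $\phi$, and by the chain rule it is preserved by $f$. A tuple $\xi$ is \emph{generic of valuation $t$} if its entries are new variables, valued by the Gauss valuation with $v(\xi_i)=t$.

\begin{lem}\label{lem:lift}
For every $p\in X$ and $t>0$ there is a point $q\in X$, $t$-close to $p$, such that $\nu_q$ is a valuation on $R$ of level at most $bt$.
\end{lem}

\begin{proof}
Translate $p|_{R_0}$ by a generic $d$-tuple of valuation $bt$, and call the result $q_0$. Then $\nu_{q_0}(\phi)=\min_\alpha(\nu_p(\partial_x^\alpha\phi)+bt|\alpha|)$ is a valuation on $R_0$ of level at most $bt$. We may assume $\K$ algebraically closed, so that $q_0$ has $b$ extensions $q$ to $R$.

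Let $\ell=\sum s_ix_i$, with indeterminate coefficients $s_i$, and let $\chi$ be its characteristic polynomial over $R_0[s]$. At $p$, this polynomial has the root $\ell(p)$. At $q_0$, its roots are the $\ell(q)$. The two specializations of $\chi$ agree up to terms of valuation at least $bt$. Using the Gauss valuation with $v(s_i)=0$, we get $\sum_qv(\ell(p)-\ell(q))\geq bt$. So for some $q$, all the $\xi_i=x_i(q)-x_i(p)$ have valuation at least $t$.

The points $q$ and $p+\xi$ agree on $R_0[x_{d+1},\dots,x_N]$. In particular, both annihilate the minimal polynomials of $x_{d+1},\dots,x_N$ over $R_0$. By Weierstrass division they agree on $P$.
\end{proof}

\subsection{The size of a valuation}\label{sec:size}
Let $\p\neq\m$ be a prime of $R$ that is \emph{fixed}, meaning $(f^*)^{-1}\p=\p$. Let $V\subseteq X$ be the corresponding subvariety, of dimension $e$. Let $S$ be the normalization of $R/\p$, and keep the notation of \S1. Then $f^*$ induces injective endomorphisms of $S$ and $L$.

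The subspaces of $\Omega_L$ spanned by $d(f^{n*}L)$ decrease with $n$. \emph{We replace $f$ by an iterate so that they coincide for all $n\geq1$}, and denote their dimension by $\rho\geq1$. It can happen that $\rho<e$, since an injective homomorphism of complete local rings need not have full rank.

Choose $z_1,\dots,z_e\in R$ whose differentials form a basis of $\Omega_L$, such that the first $\rho$ span this subspace. Let $\partial_i$ be the dual derivations of $L$. Let $S'\subseteq L$ be the ring generated by all $\partial^\alpha f^*\phi$ with $\phi\in R$, and let $L'=\Frac S'$. The field $L'$ contains $f^*L$, is stable under every $\partial_i$, and is annihilated by $\partial_i$ for $i>\rho$. The chain rule gives
\begin{equation}\label{eq:chain}
\partial_if^*\psi=\sum_{j\leq\rho}(\partial_if^*z_j)\,f^*(\partial_j\psi)\qquad(\psi\in L').
\end{equation}
The matrix $J=(\partial_if^*z_j)_{i,j\leq\rho}$ is invertible, because $f^2$ has rank $\rho$ on $V$.

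Let $\mathfrak P\subset P$ be the preimage of $\p$. Choose $g_1,\dots,g_{N-e}\in\mathfrak P$ and $s\notin\mathfrak P$ with $s\mathfrak P\subseteq(g)$. Lift the $z_i$ to $P$. Then $\Delta=\det\partial(z,g)/\partial x$ does not lie in $\mathfrak P$. Fix a multiple $h\in\m\smallsetminus\p$ of $s\Delta^2$, divisible enough that
\begin{equation}\label{eq:h}
hS\subseteq R/\p,\qquad h^{|\alpha|}\partial^\alpha S\subseteq S,\qquad h\frac{\partial}{\partial u_j}\in\sum_iS\partial_i,\qquad hJ^{-1}\in\mathrm{Mat}_\rho(S).
\end{equation}
For the second condition it suffices that $h_1^2$ divide $h$, where $h_1\partial_iS\subseteq S$ for all $i$. We identify valuations on $S$ with semivaluations on $R$ of support $\p$. By the first condition, applied to powers, $\dist$ is the same whether computed on $R$ or on $S$.

\begin{defi}
For a valuation $\mu$ on $S$, let $\delta(\mu)\in[0,\infty]$ be the least $\tau\geq0$ such that every $\partial_i$ lowers $\mu|_{L'}$ by at most $\tau$. The \emph{size} of $\mu$ is $\sigma(\mu)=\delta(\mu)+\mu(h)$.
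\end{defi}

The size is homogeneous of degree one and weakly lower semicontinuous.

\begin{lem}\label{lem:size}
Let $\mu$ be a valuation on $S$ of finite size.
\begin{enumerate}
\item[1.] We have $\sigma(f_*\mu)\leq\sigma(\mu)+(f_*\mu)(h)$.
\item[2.] For $\tau>\sigma(\mu)$, the formula $\mu^{[\tau]}(\psi)=\min_\alpha(\mu(\partial^\alpha\psi)+\tau|\alpha|)$ defines a valuation on $S$ of level at most $2\tau$. It has the same center as $\mu$, and $f_*\mu^{[\tau]}=f_*\mu$.
\item[3.] If $\q=\n$, or if $\q\neq0$ is the center of $\mu$, then $\mu\leq C\sigma(\mu)\ord_\q$ on $f^*S$. Here $C$ depends on $\q$ but not on $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Solving \eqref{eq:chain} for $f^*(\partial_j\psi)$ gives $\delta(f_*\mu)\leq\delta(\mu)+\mu(h)$, which is part 1.

The function $\mu^{[\tau]}$ is a Gauss valuation of the Taylor series of $\psi$. By \eqref{eq:h}, the term of index $\alpha$ is at least $|\alpha|(\tau-\mu(h))$. So the minimum exists and the center is unchanged. On $L'\cap S\supseteq f^*S$, the minimum is attained at $\alpha=0$. Each $\partial_i$ lowers $\mu^{[\tau]}$ by at most $\tau$, and $\mu^{[\tau]}(h)<\tau$, so the level is at most $2\tau$. This proves part 2. Part 3 follows from part 2 and Lemma~\ref{lem:izumi}.
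\end{proof}

\subsection{Shadowing}
Let $\partial_1,\dots,\partial_N$ be the derivations of $P[1/\Delta]$ dual to $(z,g)$. The first $e$ induce the derivations above, and $\Delta^{2|\alpha|-1}\partial^\alpha P\subseteq P$ for $\alpha\neq0$. Specializing the formal inverse function theorem at a point $p$ gives the following form of Hensel's lemma. If $v(\zeta)>2\nu_p(\Delta)$, there is a unique $\xi$ with $v(\xi)>\nu_p(\Delta)$ and $(z,g)(p+\xi)=(z,g)(p)+\zeta$. It satisfies $v(\xi)\geq v(\zeta)-\nu_p(\Delta)$, and
\begin{equation}\label{eq:taylor}
\phi(p+\xi)=\sum_\alpha(\partial^\alpha\phi)(p)\,\zeta^\alpha/\alpha!\qquad(\phi\in P).
\end{equation}

\begin{lem}\label{lem:local}
\begin{enumerate}
\item[1.] Let $q\in X$ satisfy $\nu_q(\p)\geq t>2\nu_q(h)$. There is a point $\bar q\in V$, defined over the same field, that is $(t-\nu_q(h))$-close to $q$ and has $z(\bar q)=z(q)$.
\item[2.] Let $p,p'\in V$ be $t$-close. If $\nu_p$ is a valuation on $S$ with $\sigma(\nu_p)<t$, then $f_*\nu_{p'}=f_*\nu_p$.
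\end{enumerate}
\end{lem}

\begin{proof}
For part 1, take $\zeta=(0,-g(q))$. The resulting point satisfies $g=0$ and $s\neq0$, so it lies in $V$. For part 2, apply \eqref{eq:taylor} to $f^*\phi$, with $\zeta=(z(p')-z(p),0)$ and $\phi\notin\p$. Since $v(\zeta)>\delta(\nu_p)$, the term with $\alpha=0$ has strictly the smallest valuation.
\end{proof}

\begin{prop}\label{prop:shadow}
Let $p\in V$ be such that $\mu=\nu_p$ is a valuation on $S$. Suppose that $\sigma(f^j_*\mu)\leq\sigma_j$ for a nondecreasing sequence of positive numbers $\sigma_j$. Let $q\in X$ be $2\sigma_0$-close to $p$, let $n\geq1$, and suppose that
\[
\nu_q(f^{j*}\p)\geq t_j\geq3\sigma_{j+1}\qquad(0\leq j<n).
\]
Then $f^n(q)$ is $\frac23t_{n-1}$-close to a point of $V$ with valuation $f^n_*\mu$.
\end{prop}

\begin{proof}
Suppose that $q_j=f^j(q)$ is $2\sigma_j$-close to a point $p_j\in V$ with valuation $f^j_*\mu$. Then $\nu_{q_j}(h)\leq\sigma_j$, so the point $\bar q_j$ of Lemma~\ref{lem:local}(1) is $\frac23t_j$-close to $q_j$. It is therefore $2\sigma_j$-close to $p_j$. By Lemma~\ref{lem:local}(2), the point $p_{j+1}=f(\bar q_j)$ has valuation $f^{j+1}_*\mu$. It is $\frac23t_j$-close to $q_{j+1}$, and $\frac23t_j\geq2\sigma_{j+1}$. The result follows by induction.
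\end{proof}

\section{Purely exponential growth}

\begin{thm}\label{thm:growth}
We have $c<\infty$, and $c(f^n)\geq\kappa c^n$ for some $\kappa>0$ and all $n$.
\end{thm}

\subsection{Orbits of maximal growth}
Keep the setting of \S\ref{sec:size}. Let $\Sigma_n$ be the least constant such that $\sigma(f^n_*\mu)\leq\Sigma_n\sigma(\mu)$ for all valuations $\mu$ on $S$ of finite size. By Lemma~\ref{lem:size}, parts 1 and 3, these constants are finite. They are submultiplicative, so $\lambda=\lim\Sigma_n^{1/n}$ exists and $\Sigma_n\geq\lambda^n$. If $\mu$ is divisorial and centered at $\n$, then $\sigma(f^n_*\mu)\geq\mu(f^{n*}h)\geq c(f^n)\mu(\m)$. Hence
\[
1<c\leq\lambda<\infty.
\]
Taking $\p=0$ proves the first assertion of the theorem.

Call a sequence $(\eta_i)_{i\in\Z}$ of valuations on $S$ an \emph{extremal orbit} if
\[
f_*\eta_i=\eta_{i+1},\qquad\sigma(\eta_i)\leq\lambda^i,\qquad\eta_0(h)>0.
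\]

\begin{lem}\label{lem:extremal}
There is an extremal orbit whose centers in $S$ form a periodic sequence.
\end{lem}

\begin{proof}
We first describe a way to produce extremal orbits. Suppose given valuations $\mu_n$ such that
\begin{equation}\label{eq:slow}
a_{n,j}:=\log\big(\lambda^{-j}\sigma(f^j_*\mu_n)\big)=o(n)\quad\text{uniformly for }0\leq j\leq n.
\end{equation}
Choose positive numbers $\epsilon_n\to0$ with $|a_{n,j}|\leq\epsilon_n^2n$. Let $j_n$ maximize $a_{n,j}-\epsilon_n|j-\lfloor n/2\rfloor|$. Then $j_n=n/2+o(n)$ and $a_{n,j_n+i}\leq a_{n,j_n}+\epsilon_n|i|$. Along a free ultrafilter, put
\[
\eta_i=\lim_n\frac{f_*^{j_n+i}\mu_n}{\sigma(f_*^{j_n}\mu_n)}.
\]
By Lemma~\ref{lem:size}(3), applied one step earlier in the orbit, these weak limits are finite on $S\smallsetminus\{0\}$. Lower semicontinuity gives $\sigma(\eta_i)\leq\lambda^i$. Lemma~\ref{lem:size}(1), applied before taking the limit, gives $\eta_0(h)\geq1-1/\lambda$. So $(\eta_i)$ is an extremal orbit.

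Extremal orbits exist. Indeed, choose $\mu_n$ of size one with $\sigma(f^n_*\mu_n)\geq\Sigma_n/2$. Then $\lambda^n/(2\Sigma_{n-j})\leq\sigma(f^j_*\mu_n)\leq\Sigma_j$, which implies \eqref{eq:slow}.

Among all extremal orbits $(\eta_i)$, with centers $\q_i$, choose one that minimizes
\[
H=\limsup_{i\to-\infty}\operatorname{height}\q_i.
\]
The valuations $\mu_n=\lambda^n\eta_{-n}$ satisfy \eqref{eq:slow}, because $\lambda^n\sigma(\eta_0)/\Sigma_{n-j}\leq\sigma(f^j_*\mu_n)\leq\lambda^j$. They produce a new extremal orbit, with centers $\q_i'$. Each $\q_i'$ is finitely generated, so it is contained in $\q_{j_n-n+i}$ for infinitely many $n$. Note that $j_n-n\to-\infty$. Thus every $\q_i'$ has height at most $H$, and by minimality some $\q_i'$ has height exactly $H$. This prime then equals $\q_l$ for arbitrarily negative $l$. Since $\q_{l+1}=(f^*)^{-1}\q_l$ for all $l$, the sequence $(\q_l)$ is periodic.
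\end{proof}

\subsection{The induction}
Call a prime $\p\subset R$ \emph{good} if it is fixed by some iterate $f^a$ and there is $\kappa>0$ with
\[
\ord_\p(f^{an*}\p)\geq\kappa c^{an}\qquad\text{for all }n\geq0.
\]
The zero ideal is good. Since $c(f^n)$ is nondecreasing, Theorem~\ref{thm:growth} will follow once $\m$ is shown to be good. As $R$ is Noetherian, the next proposition suffices.

\begin{prop}
Every good prime $\p\neq\m$ is strictly contained in a good prime.
\end{prop}

\begin{proof}
After passing to an iterate, we may assume that $a=1$ and that we are in the setting of \S\ref{sec:size}. Let $(\eta_i)$ be the orbit from Lemma~\ref{lem:extremal}, and let $m$ be a period of its centers. Let $\q\subset S$ be the center of $\eta_0$, and let $\p'$ be its preimage in $R$. The prime $\p'$ is fixed by $f^m$ and contains both $\p$ and $h$. We show that it is good. Below, $n$ is a positive multiple of $m$, and constants do not depend on $n$.

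For $\phi\in\q$, Lemma~\ref{lem:size}(3) gives
\[
0<\eta_0(\q)\leq\eta_0(\phi)=\eta_{-n}(f^{n*}\phi)\leq C\lambda^{-n}\ord_\q(f^{n*}\phi).
\]
Since $\eta_n(\phi)\geq\eta_0(\q)\ord_\q(f^{n*}\phi)$, we obtain
\begin{equation}\label{eq:onV}
\eta_n(\p')\geq\lambda^n/C.
\end{equation}

It remains to transfer this estimate from $V$ to $X$. Let $p\in V$ be a point with $\nu_p=\eta_0$. Put $t=B(\lambda/c)^n$, where $B$ is a large constant. Lemma~\ref{lem:lift} gives a point $q\in X$, $t$-close to $p$, such that $\nu_q$ has level at most $bt$. The center of $\nu_q$ is $\p'$. We claim that
\begin{equation}\label{eq:deep}
\nu_q(f^{j*}\p)\geq\tfrac12\kappa c^jt\qquad(j\geq0).
\end{equation}
This is trivial if $\p=0$. Otherwise, choose $w\in R\smallsetminus\p$ such that $\nu(w)\geq\nu(\p)$ for each Rees valuation $\nu$ of $\p$ whose center is strictly larger than $\p$. If $\ord_\p\psi\geq l$, then $w^l\psi$ is integral over $\p^l$, as one checks on the Rees valuations. For $B>2\eta_0(w)$ we have $\nu_q(\p)\geq t$ and $\nu_q(w)=\eta_0(w)<t/2$. Hence $\nu_q(\psi)\geq lt/2$, and \eqref{eq:deep} follows because $\p$ is good.

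For $j\leq n$, the right side of \eqref{eq:deep} is at least $\frac12\kappa B\lambda^j$. This exceeds $3\lambda^{j+1}$ when $B$ is large. So Proposition~\ref{prop:shadow} applies with $\sigma_j=\lambda^j$, and $f^n(q)$ is $2\lambda^n$-close to a point with valuation $\eta_n$. By \eqref{eq:onV}, $\nu_q(f^{n*}\p')\geq\lambda^n/C$. Lemma~\ref{lem:izumi}, applied on $R$, now gives
\[
\ord_{\p'}(f^{n*}\p')\geq\frac{\lambda^n}{Ct}=\frac{c^n}{CB}.\qedhere
\]
\end{proof}

\section{Compactness of orbits}

From now on, $\p$ denotes the set
\[
\p=\{\phi\in R:\ c^{-n}\ord(f^{n*}\phi)\text{ is unbounded}\}.
\]
By Theorem~\ref{thm:growth}, $\ord(f^{(n+m)*}\phi)\geq\kappa c^n\ord(f^{m*}\phi)$. So if this sequence is unbounded, it tends to infinity. Since $\ord$ is comparable to a valuation, $\p$ is a prime ideal. It is fixed, and $\p\neq\m$ because $c(f^n)\leq c^n$. For every $\nu\in\V$,
\begin{equation}\label{eq:dichotomy}
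T^n\nu(\p)\to\infty,\qquad\sup_nT^n\nu(\phi)<\infty\quad(\phi\notin\p),\qquad\inf_nT^n\nu(\m)>0.
\end{equation}
The prime $\p$ does not change when $f$ is replaced by an iterate. In this section we pass to an iterate for which \S\ref{sec:size} applies to $\p$. For $\tau\geq1$, let $\B_\tau$ be the set of valuations $\mu$ on $S$ with $\mu(\n)\geq1/\tau$ and $\sigma(\mu)\leq\tau$.

\subsection{Reduction to orbits of bounded size}
When $V$ lies in the singular locus of $X$, we need the following standard fact, which we prove in our formal setting.

\begin{lem}\label{lem:torsion}
Torsion elements of $\bigwedge^\rho\Omega_R$ restrict to zero in $\bigwedge^\rho\Omega_L$.
\end{lem}

\begin{proof}
We may assume $\p\neq0$. Let $\mathcal O$ be the valuation ring of a Rees valuation of $\p R_\p$. It is essentially of finite type over $R$, and its residue field $E$ has transcendence degree $d-e-1$ over $L$. Define $\Omega_{\mathcal O}$ and $\Omega_E$ from finite presentations over $P$, as in \S1.1. In characteristic zero, $\Omega_L\otimes E$ injects into $\Omega_E$, and $\dim\Omega_E=d-1$. Thus $\Omega_{\mathcal O}$ is generated by $d$ elements. It has rank $d$, so it is free. A torsion form therefore vanishes over $\mathcal O$, hence over $E$, hence over $L$.
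\end{proof}

\begin{prop}\label{prop:reduce}
Let $\nu\in\V$. There are $\tau\geq1$ and valuations $\mu_n\in\B_\tau$, defined for large $n$, such that $T\mu_n=\mu_{n+1}$ and, for each $\phi\notin\p$, we have $T^n\nu(\phi)=\mu_n(\phi)$ for all sufficiently large $n$.
\end{prop}

\begin{proof}
\textbf{Step 1: a bound on minors.}
Let $D_1,\dots,D_d$ be a basis of the derivations of $\Frac R$, scaled so as to preserve $R$. Let $l_n$ be the least order of a $\rho\times\rho$ minor of the matrix $(D_if^{n*}z_j)_{i\leq d,\,j\leq\rho}$. We claim that $l_n=O(c^n)$.

Evaluation on the $D_i$ embeds $M=(\bigwedge^\rho\Omega_R)/\text{torsion}$ in a finite free module. By the Artin--Rees lemma, the class of $df^{n*}z_1\wedge\dots\wedge df^{n*}z_\rho$ lies in $\m^{l_n-C}M$. Restrict this form to $V$, using Lemma~\ref{lem:torsion}, and evaluate it on $\partial_1,\dots,\partial_\rho$. By the chain rule we get
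\[
\prod_{i<n}f^{i*}(\det J)\in h^{-\rho}\,\m^{l_n-C}S.
\]
Let $\eta$ be a weak limit point of $T^n\nu$. By \eqref{eq:dichotomy}, it is a valuation on $S$ centered at $\n$, and $\eta(f^{i*}h)=O(c^i)$. By \eqref{eq:h}, $\eta(f^{i*}\det J)\leq\rho\,\eta(f^{i*}h)$. Applying $\eta$ to the last display proves the claim.

\textbf{Step 2: projection to $V$.}
Let $q$ be the tautological point with values in the completion $\K$ of $(\Frac R,\nu)$. Put $q_n=f^n(q)$ and $t_n=\min\{\nu(f^{n*}\p),nc^n\}$. Then $t_n/c^n\to\infty$, while $\nu_{q_n}(h)=O(c^n)$. For large $n$, Lemma~\ref{lem:local}(1) gives a $\K$-point $\bar q_n\in V$ that is $\frac12t_n$-close to $q_n$, with $z_j(\bar q_n)=f^{n*}z_j$.

By Step 1, some minor has $\nu$-value $O(c^n)$. Cramer's rule then gives derivations $E_1,\dots,E_\rho$ of $\Frac R$ that lower $\nu$ by $O(c^n)$ and such that $(E_if^{n*}z_j)_{i,j\leq\rho}$ is the identity matrix. They extend continuously to $\K$. The point $\bar q_n$ is centered at $\m$, so the chain rule applies to it. As $\partial_jS'=0$ for $j>\rho$, it gives
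\[
E_i\big(\psi(\bar q_n)\big)=(\partial_i\psi)(\bar q_n)\qquad(\psi\in S',\ i\leq\rho).
\]
Here $\psi(\bar q_n)$ makes sense because $S'\subseteq S[1/h]=(R/\p)[1/h]$. Thus the $\partial_i$ lower $\nu_{\bar q_n}|_{S'}$ by $O(c^n)$.

To ensure that the support is exactly $\p$, move $\bar q_n$ within $V$ by \eqref{eq:taylor}. Take $(\zeta_1,\dots,\zeta_e)$ generic of valuation $t_n$, and the other $\zeta_i$ zero. The new point $p_n$ is still $\frac12t_n$-close to $q_n$, and
\[
\nu_{p_n}(\psi)=\min_\alpha\big(\nu_{\bar q_n}(\partial^\alpha\psi)+t_n|\alpha|\big).
\]
Its support is a proper ideal of $S[1/h]$ that is stable under the $\partial_i$, hence under the $\partial/\partial u_j$. Such an ideal meets $S_0$ trivially, so it is zero. For large $n$, $\nu_{p_n}$ agrees with $\nu_{\bar q_n}$ on $S'$. Therefore $\nu_{p_n}$ is a valuation on $S$ of size $O(c^n)$.

\textbf{Step 3: an exact orbit.}
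The points $p_{n+1}$ and $f(p_n)$ are $\frac12\min\{t_n,t_{n+1}\}$-close. By Lemma~\ref{lem:local}(2), $f_*\nu_{p_{n+1}}=f_*^2\nu_{p_n}$ for large $n$. So the valuations $\mu_{n+1}=c^{-n-1}f_*\nu_{p_n}$ form a $T$-orbit, and their sizes are bounded. Since $f(p_n)$ is $\frac12t_n$-close to $q_{n+1}$, the remaining assertions follow from \eqref{eq:dichotomy}.
\end{proof}

\subsection{From weak to metric convergence}

\begin{prop}\label{prop:compact}
Let $\mu_n$ be valuations such that $T^i\mu_n\in\B_\tau$ for $0\leq i\leq n$. Then $T^{n+1}\mu_n$ converges for $\dist$ along every free ultrafilter.
\end{prop}

\begin{proof}
All limits are taken along the ultrafilter. For $j\geq0$, let $\eta_{-j}$ be the weak limit of $T^{n-j}\mu_n$. It is a valuation by Lemma~\ref{lem:size}(3), and it belongs to $\B_\tau$.

We first show that $T^n\mu_n\to\eta_0$ uniformly on $W\smallsetminus\{0\}$, for any $k$-subspace $W\subset L$ of finite dimension $m$. Fix $j\geq1$ and write $\mu=T^{n-j}\mu_n$. Let $\phi_1,\dots,\phi_m$ be a basis of $f^{j*}W\subset L'$ that is orthogonal for $\eta_{-j}$. Let $\Omega$ be the determinant given by Lemma~\ref{lem:wronskian}.

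For a nonzero $\phi=\sum a_l\phi_l$, choose $i$ with $a_i\neq0$ and $\eta_{-j}(\phi_i)=\eta_{-j}(\phi)$. Replacing $\phi_i$ by $\phi$ multiplies $\Omega$ by $a_i$. Since $\delta(\mu)\leq\tau$, expanding this new determinant gives the upper bound in
\[
\min_{a_l\neq0}\mu(\phi_l)\leq\mu(\phi)\leq\mu(\Omega)-\sum_{l\neq i}\mu(\phi_l)+m^2\tau.
\]
The lower bound is the valuation inequality. Only the finitely many elements $\Omega,\phi_1,\dots,\phi_m$ occur in these bounds, and $\eta_{-j}(\Omega)\leq\sum\eta_{-j}(\phi_l)$. Hence $|\mu-\eta_{-j}|\leq m^2\tau+o(1)$ uniformly on $f^{j*}W\smallsetminus\{0\}$. Dividing by $c^j$, we find
\[
\lim_n\sup_{W\smallsetminus\{0\}}|T^n\mu_n-\eta_0|\leq m^2\tau c^{-j}.
\]
Since $j$ is arbitrary, the convergence is uniform.

Now put $\beta_n=(T^n\mu_n)^{[2\tau]}$ and $\beta=\eta_0^{[2\tau]}$. These valuations have level at most $4\tau$ and value at least $1/\tau$ on $\n$. On a finite-dimensional subspace $W\subset S$ they are uniformly bounded away from the zero vector, by Lemma~\ref{lem:izumi}. In the minimum defining them, the term of index $\alpha$ is at least $\tau|\alpha|$, so only finitely many $\alpha$ matter on $W$. The first part of the proof, applied to the spaces $\partial^\alpha W$, shows that $\beta_n\to\beta$ uniformly on $W\smallsetminus\{0\}$. Lemma~\ref{lem:metric} then gives
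\[
\dist(T^{n+1}\mu_n,T\eta_0)=\dist(T\beta_n,T\beta)\leq\dist(\beta_n,\beta)\to0.\qedhere
\]
\end{proof}

\section{Proofs of Theorems A, B and C}

We use two classical facts about a compact metric space. A surjective non-expanding self-map is an isometry. Moreover, the powers of an isometry are dense in a compact group, so arbitrarily high powers are uniformly close to the identity, and continuous functions are almost periodic along orbits.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $f$ is dominant, for each derivation $D$ of $\Frac R$ there is a derivation $D'$ with $f^*\circ D=D'\circ f^*$. Hence $T\V\subseteq\V$. It follows that $T\A\subseteq\A$, and that $\A$ does not change when $f$ is replaced by an iterate. As $T$ is non-expanding, the theorem for an iterate implies the theorem for $f$. We may therefore work in the setting of \S4.

Let $\A_\tau$ be the union of the bi-infinite $T$-orbits contained in $\B_\tau$, and put $\A'=\bigcup_\tau\A_\tau$. We prove the theorem for $\A'$ and then check that $\A'=\A$.

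\emph{The metric.} Any $\eta\in\A_\tau$ equals $T(\mu^{[2\tau]})$ for some $\mu\in\B_\tau$, and $\mu^{[2\tau]}$ is comparable to $\ord_\n$. So $\dist$ is finite on $\A'$. A weak limit of bi-infinite orbits in $\B_\tau$ is again such an orbit. Proposition~\ref{prop:compact} therefore shows that $\A_\tau$ is compact for $\dist$. Since $T\A_\tau=\A_\tau$, the map $T$ is a bijective isometry of each $\A_\tau$, and hence of their increasing union.

Suppose that $\eta\in\A'$ is within distance $l$ of a point of $\A_\tau$. The same then holds for every $T^i\eta$, $i\in\Z$. Thus $T^i\eta(\n)\geq e^{-l}/\tau$ and $T^i\eta(h)\leq e^l\tau$. By Lemma~\ref{lem:size}(1), the finite number $\bar\sigma=\sup_i\sigma(T^i\eta)$ satisfies $\bar\sigma\leq\bar\sigma/c+e^l\tau$. So every bounded subset of $\A'$ lies in some $\A_{\tau'}$, and closed balls are compact.

\emph{The map $r$.} Let $\nu\in\V$, and let $\mu_n\in\B_\tau$ be the orbit from Proposition~\ref{prop:reduce}. By Proposition~\ref{prop:compact}, a subsequence $\mu_{n_i}$ converges for $\dist$ to some $\eta'$. Taking weak limits of the shifted sequences shows that $\eta'\in\A_\tau$. After a further extraction, $T^{-n_i}\eta'$ converges to some $\eta\in\A_\tau$. Then $\dist(\mu_n,T^n\eta)$ is nonincreasing and tends to zero along $(n_i)$, so it tends to zero. We put $r(\nu)=\eta$.

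Any two points of $\A'$ return simultaneously close to themselves at arbitrarily large times. This shows that $r(\nu)$ is unique. It also shows that an inequality $\nu\leq e^l\nu'$ passes to $r(\nu)$ and $r(\nu')$, so $r$ is non-expanding.

\emph{Surjectivity.} Let $\eta\in\A_\tau$, and let $p\in V$ have $\nu_p=\eta$. By Lemma~\ref{lem:lift}, for any $t>0$ there is a point $q\in X$, $t$-close to $p$, with $\nu_q\in\V$. For every such point and $t\geq1$,
\[
\nu_q(f^{j*}\p)\geq t_j:=\max\{t,\ \tau^{-1}\ord(f^{j*}\p)\}.
\]
We have $c^{-j}\ord(f^{j*}\p)\to\infty$. So if $t$ exceeds a constant depending only on $\tau$, Proposition~\ref{prop:shadow} applies for all $n$, with $\sigma_j=\tau c^j$. It gives $T^n\nu_q(\phi)=T^n\eta(\phi)$ for each $\phi\notin\p$ and large $n$. Hence $r(\nu_q)=\eta$.

Finally, the weak limit points of $T^n\nu$ are those of $T^nr(\nu)$. They lie in $\A'$ and include $r(\nu)$. Thus $\A=\A'$.
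\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\nu_1,\dots,\nu_l\in\V$ be the Rees valuations of $\m$, normalized by $\nu_i(\m)=1$. Since $R$ is complete and reduced, Rees's theorems show that $\min_i\nu_i-\ord$ is bounded on $R\smallsetminus\{0\}$; see \cite[Chapters 9 and 10]{SH}. Applying Theorem~\ref{thm:B} to generators of $\m$, we obtain
\[
c^{-n}c(f^n)=\min_iT^n\nu_i(\m)+o(1)=a(n)+o(1),\qquad a(n):=\min_iT^nr(\nu_i)(\m).
\]
The function $\eta\mapsto\eta(\m)$ is continuous and positive on the compact orbit closures of the $r(\nu_i)$, where $T$ is an isometry. So $a$ is almost periodic and $\inf a>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Again we may pass to an iterate.

For part 1, take $P=R=k[[x_1,\dots,x_d]]$. For $\eta\in\A$ and $t>0$, put
\[
\eta_t(\phi)=\min_\alpha\big(\eta(\partial_x^\alpha\phi)+t|\alpha|\big).
\]
This is the valuation of a generic translate, of valuation $t$, of a point representing $\eta$. It belongs to $\V$, and $\dist(\eta_t,\eta'_{t'})\leq\max\{\dist(\eta,\eta'),|\log(t/t')|\}$. By the proof of surjectivity above, $r(\eta_t)=\eta$ for large $t$, uniformly on bounded subsets of $\A$. At $t=\eta(\m)$ we have $\eta_t=\eta(\m)\ord$. Hence $(\eta,\gamma)\mapsto r(\eta_{\gamma\eta(\m)})$ extends continuously to $\A\times[1,\infty]$. It is a homotopy from a map into the ray through $r(\ord)$ to the identity. Thus $\A$ is contractible.

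For part 2, we may assume $f^*\m\subseteq wR$. Then $w\notin\p$, because $\p$ is fixed and differs from $\m$. Let $\eta,\eta'\in\A$, and let $\alpha$ and $\beta$ be the best constants with $\alpha\eta'\leq\eta\leq\beta\eta'$. Applying $T$ can only improve these constants. By simultaneous recurrence, it leaves them unchanged.

Let $\psi\in\m\smallsetminus\p$. Among the elements of $R$ congruent to $f^*\psi$ modulo $\p$, choose $\phi$ of maximal order $m\geq1$. Then $w^m$ divides $f^*\phi$, so
\[
c^2(T^2\eta-\alpha T^2\eta')(\psi)=(\eta-\alpha\eta')(f^*\phi)\geq m\big(\eta(w)-\alpha\eta'(w)\big).
\]
On the other hand, Lemma~\ref{lem:size}(3) and the Artin--Rees lemma for $R/\p\subseteq S$ give
\[
T^2\eta'(\psi)\leq C\ord_\n(f^*\psi)\leq Cm.
\]
If $\eta(w)>\alpha\eta'(w)$, then $T^2$ would strictly improve $\alpha$. So $\eta(w)=\alpha\eta'(w)$, and symmetrically $\eta(w)=\beta\eta'(w)$. Hence $\alpha=\beta$, and $\A$ is a ray. The map $T$ acts on this ray by a scalar, which equals one because orbits are relatively compact.
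\end{proof}

\section{Examples}

The first example shows that the linear recurrences of \cite{GR14} do not extend to $(\C^3,0)$. The mechanism is the one found by Hasselblatt and Propp \cite{HP} for degrees of monomial maps. The second shows that orbits in $\A$ need not be periodic. For $d=2$, it is the irrational rotation at a cusp from \cite{GR21}.

\begin{ex}\label{ex:monomial}
Let $f(x,y,z)=(y^3,xz,x^6)$. The orders $a_n,b_n,e_n$ of the components of $f^n$ are given by
\[
\begin{pmatrix}a_n\\ b_n\\ e_n\end{pmatrix}=\begin{pmatrix}0&3&0\\1&0&1\\6&0&0\end{pmatrix}^{\!n}\begin{pmatrix}1\\1\\1\end{pmatrix}.
\]
The eigenvalues are $3$, $\zeta$ and $\bar\zeta$, where $\zeta=(-3+\sqrt{-15})/2$ has modulus $\sqrt6$. One finds $3^{-n}(a_n,b_n,e_n)\to\frac78(1,1,2)$. So $c_\infty=3$ and $c(f^n)/3^n\to7/8$.

We have $a_n-b_n=\operatorname{Re}(\gamma\zeta^n)$ with $\gamma\neq0$. The only roots of unity in $\Q(\sqrt{-15})$ are $\pm1$, so $\zeta/\bar\zeta$ is not one. Hence $a_n-b_n$ takes both signs on every infinite arithmetic progression. For large $n$,
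\[
a_n-c(f^n)=\max\{a_n-b_n,0\}.
\]
This sequence has infinitely many zeros but vanishes on no infinite progression. By the Skolem--Mahler--Lech theorem, $c(f^n)$ does not eventually satisfy a linear recurrence.
\end{ex}

\begin{ex}\label{ex:cusp}
Let $F\subset\R^d$ be a totally real number field of degree $d\geq2$, and let $U$ be its group of totally positive units. Let $R$ be the ring of $U$-invariant formal series $\sum a_\xi q^\xi$, where $\xi$ is zero or a totally positive integer of $F$. This is the completed local ring of a Hilbert modular cusp, which is normal of dimension $d$ \cite{Fre}. Each $t\in\R_{>0}^d$ defines a quasimonomial valuation
\[
\nu_t\Big(\sum a_\xi q^\xi\Big)=\min\Big\{\sum_it_i\xi_i:a_\xi\neq0\Big\},
\]
and this embeds $\R_{>0}^d/U$ in $\V$.

Let $\alpha$ be a totally positive integer of $F$, no power of which lies in $\Q\cdot U$. Put $f^*q^\xi=q^{\alpha\xi}$, so that $f_*\nu_t=\nu_{\alpha t}$. By Dirichlet's unit theorem, $\{\prod t_i=1\}/U$ is a compact torus of dimension $d-1$. It follows that $c_\infty=\Nm(\alpha)^{1/d}>1$, and $T$ acts on this torus as translation by $\alpha/c_\infty$. Every point of the torus is recurrent, so the torus lies in $\A$.

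The translation has infinite order, so the closure of the orbit of $t$ contains a curve $s\mapsto te^{sv}$ with $v\neq0$. Along this curve, the value of $\m$ is locally a minimum of finitely many strictly convex functions of $s$, so it is not constant. Hence the limit points of $\nu_t(f^{n*}\m)/c_\infty^n$ include a whole interval.
\end{ex}

\end{document}
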